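\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ord}{\mathrm{ord}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{rmq}{Remark}[section]
\newenvironment{pf}{\noindent\textsl{Proof.}}{\hfill$\square$\medskip}
\numberwithin{equation}{section}

\title{ON FRIEDMAN'S THEOREM AND WASHINGTON'S CONJECTURE FOR IMAGINARY QUADRATIC FIELDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

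\begin{document}
\maketitle

\begin{abstract}
Let $k$ be an imaginary quadratic field, let $p$ be a prime unramified in $k$, and let $k_n$ be the $n$-th layer of the anticyclotomic $\Z_p$-extension of $k$.
For a prime $\ell\neq p$, we study the $\ell$-class groups along the cyclotomic $\Z_\ell$-extension of $k_n$.
If $\ell\geq5$, we prove that they no longer depend on $n$ when $n$ is large, whatever the decomposition of $\ell$ in $k$. In particular the Iwasawa invariants $\mu_\ell$, $\lambda_\ell$, $\nu_\ell$ of $k_n$ stabilize.
For $\ell=3$ and $k=\Q(\sqrt{-3})$ we determine their growth exactly. When $p\equiv2\bmod 3$ it occurs at every other layer only, so that the formula conjectured by Washington in 1975 fails for a $\Z_p$-extension of $\Q(\mu_9)$.
The proofs rest on the supersingular reduction of elliptic units.
\end{abstract}

\section{Introduction.}

Let $k\subset\C$ be an imaginary quadratic field, with ring of integers $\cO$. Fix a prime $p$ unramified in $k$, and an odd prime $\ell\neq p$.
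We write $k_n$ for the layer of degree $p^n$ in the anticyclotomic $\Z_p$-extension $k_\infty/k$, and we put $\Gamma_n:=\Gal(k_n/k)$.
For $a\geq0$, let $K_{n,a}$ be the layer of degree $\ell^a$ in the cyclotomic $\Z_\ell$-extension of $k_n$, and let $A_{n,a}$ be its $\ell$-class group.
The projective limit over $a$ is denoted by $A_{n,\infty}$.

For $n\geq1$ we set
\[e:=1-\frac1p\sum_{\tau\in\Gal(k_n/k_{n-1})}\tau\qquad\text{and}\qquad R_n:=e\,\Z_\ell[\Gamma_n].\]
The ring $R_n$ is a product of unramified discrete valuation rings, of total rank $\varphi(p^n)$ over $\Z_\ell$.
Because $\ell\neq p$, we have
\begin{equation}\label{split}
A_{n,a}\;\simeq\;A_{n-1,a}\oplus eA_{n,a}\qquad(0\leq a\leq\infty).
\end{equation}
Thus $eA_{n,a}$ is the part of the class group which is new at the $n$-th layer.

The main conjecture over $k$, as proved by Rubin \cite{Ru} and Vigui\'e \cite{Vi}, compares class groups with units modulo elliptic units. It does not tell how large either side is.
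For abelian extensions of $\Q$, the size is controlled by three theorems. The invariant $\mu$ vanishes \cite{FW}. The $\ell$-class number is bounded in the cyclotomic $\Z_p$-extension \cite{W2}. The Iwasawa invariants at $\ell$ stabilize along that extension (Friedman \cite{Fr}).
For the $\Z_p$-extension of $k$ ramified at one split prime, analogues of the first two are due to Gillard \cite{Gi}, Schneps \cite{Sc} and Lamplugh \cite{Lam}.

The anticyclotomic tower behaves differently, since every prime $q\neq p$ which does not split in $k$ splits completely in $k_\infty/k$.
Iwasawa \cite{Iw} used such primes to produce positive $\mu$-invariants, and Washington \cite{W1} used them to produce unbounded $\ell$-class numbers.
Washington then conjectured \cite[p.\,192]{W1} that the class numbers $h_n$ in a $\Z_p$-extension satisfy
\begin{equation}\label{wash}
\ord_\ell(h_n)=\mu p^n+\nu\quad\text{for all large $n$,}
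\end{equation}
with suitable constants $\mu$ and $\nu$. The conjecture is recalled by Lei and Valli\`eres \cite{LV}, who prove its analogue for graphs.
Kundu and Lei \cite{KL} obtained bounded $\ell$-class numbers in anticyclotomic towers under several hypotheses, in particular that $k$ has class number one and that $p$ and $\ell$ both split in $k$.
The related non-vanishing modulo $\ell$ of critical Hecke $L$-values has been studied by Hida \cite{Hi}, Finis \cite{Fi}, and Burungale, He, Kobayashi and Ota \cite{BHKO}.

We prove the following analogue of Friedman's theorem. We also treat a case where this analogue fails, and there we give the exact answer.

\begin{theo}\label{main}
$\mathrm{(i)}$ If $\ell\geq5$, there is $n_0$ such that $eA_{n,a}=0$ for all $n>n_0$ and all $0\leq a\leq\infty$.

$\mathrm{(ii)}$ Let $\ell=3$ and $k=\Q(\sqrt{-3})$, so that $K_{n,a}=k_n(\mu_{3^{a+1}})$. Put $m:=n+1$ if $p$ is odd, and $m:=n+2$ if $p=2$. There is $n_0$ such that for all $n>n_0$ we have $eA_{n,0}=0$ and, for all $1\leq a\leq\infty$,
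\[eA_{n,a}\;\simeq\;\begin{cases}0&\text{if }p^m\equiv1\bmod3,\\ R_n/3R_n\simeq(\Z/3\Z)^{\varphi(p^n)}&\text{if }p^m\equiv2\bmod3.\end{cases}\]
\end{theo}

In both cases, the cyclotomic invariants $\mu_\ell$ and $\lambda_\ell$ of $k_n$ are therefore constant for $n\geq n_0$.

\begin{cor}\label{counter}
Let $p\equiv2\bmod3$ and $k=\Q(\sqrt{-3})$. Let $h_n$ be the class number of the $n$-th layer of the $\Z_p$-extension $k_\infty(\mu_9)/\Q(\mu_9)$. There is a constant $\nu$ such that for all large $n$,
\[\ord_3(h_n)=\frac{p^{\,n'+1}}{p+1}+\nu,\]
where $n'$ is the largest even integer $\leq n$ if $p$ is odd, and the largest odd integer $\leq n$ if $p=2$.
Hence $\ord_3(h_n)/p^n$ has no limit, and \eqref{wash} is false.
\end{cor}

The theorem falls short of Iwasawa's conjecture $\mu_\ell=0$ for the fields $k_n$. It gives this vanishing for all but finitely many characters of $\Gal(k_\infty/k)$, and $n_0$ is not effective.

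Several ideas in the proof are borrowed. Taking traces of character sums goes back to Washington \cite{W2}. Combining this with the equidistribution of CM points is due to Vatsal \cite{Va}, and the reduction at an auxiliary inert prime is due to Cornut \cite{Co}. Our local computations use the period map of Gross and Hopkins \cite{GH}.
The parity in (ii) was suggested by Greenberg's observation \cite{Gr} that root numbers alternate along $k_\infty$ when $p$ is inert (see also \cite{BHKO}), but root numbers do not enter the proof.

From now on, either $\ell\geq5$, or $\ell=3$ and $k=\Q(\sqrt{-3})$.

\section{Ring class fields.}\label{ringclass}

A hat denotes finite adeles, and a superscript $(q)$ means that the component at $q$ is omitted.
We write $\cO=\Z+\Z\vartheta$ and $\cO_p:=\Z_p\otimes\cO$.
Let $H_m$ be the ring class field of the order $\mathfrak o_m:=\Z+p^m\cO$, and let $G_m:=\Gal(H_m/k)$. Then
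\[G_\infty:=\varprojlim G_m=\hat k^\times/k^\times\Z_p^\times\hat\cO^{(p)\times}.\]
Its torsion subgroup $D$ is finite, and $G_\infty/D=\Gal(k_\infty/k)$.

For $m\geq2$, the $p$-adic logarithm shows that the kernel $U_m$ of $G_\infty\to G_m$ is isomorphic to $\Z_p$, that it is generated by $1+p^m\vartheta\in\cO_p^\times$, and that $U_{m+1}=U_m^p$.
So there is an integer $m_0$ such that for $n$ large and $m:=n+m_0$, the following hold.
The group $D$ embeds in $G_m$ with quotient $\Gamma_n$. The faithful characters of $\Gamma_n$ are primitive characters of $G_m$. The primes above $p$ are totally ramified in $k_n/k_{n-1}$.
We always take $n$ this large, and $m$ always stands for $n+m_0$.

If $k=\Q(\sqrt{-3})$, the map $t\mapsto t/\bar t$ on $\cO_p^\times$ identifies $G_\infty$ with the group of units of norm $1$ in $\cO_p$, modulo $\mu_3$. It follows that $m_0=1$ for odd $p$, and $m_0=2$ for $p=2$.

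At each ramified place of $k/\Q$ choose a uniformizer, of trace zero if the place is odd.
Let $\Pi\subset\hat k^\times$ be the set of squarefree products of these ideles.
Its cardinality is a power of $2$, and it maps onto a subgroup $D_1$ of $D$, with fibres of equal size.

\begin{lm}\label{rational}
$\mathrm{(i)}$ Let $t\in\hat k^\times$ satisfy $t_p\in k^\times\Q_p^\times$. If the image of $t$ in $G_\infty$ lies in $D$, then it lies in $D_1$.

$\mathrm{(ii)}$ Let $q\neq p$ be a prime. If $q$ splits in $k$, the primes above $q$ are finitely decomposed in $k_\infty/k$. Otherwise the prime above $q$ splits completely in $k_\infty/k$.
\end{lm}

\begin{pf}
Multiplying $t$ by an element of $k^\times\hat\Q^\times$, we may assume $t_p=1$.
Suppose $t^b=\alpha u$, with $b\geq1$, $\alpha\in k^\times$ and $u\in\Z_p^\times\hat\cO^{(p)\times}$.
Looking at $p$, we get $\alpha\in\Q$.
So the ideal of $t$ is stable under complex conjugation, and is a rational multiple of a product of ramified primes. This proves (i).
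The same argument shows that the Frobenius of a split prime has infinite order in $G_\infty$. The Frobenius of a non-split prime has order at most $2$.
\end{pf}

\section{Elliptic units.}

Let $\Delta$ be the discriminant of a lattice, or of an elliptic curve with an invariant differential. For $t\in\hat k^\times$ we put
\[\delta_t:=\Delta(t\mathfrak o_m)/\Delta(t\cO).\]
This number depends only on the image of $t$ in $G_m$. It belongs to $H_m$ and is a unit outside $p$. We normalize the reciprocity map so that $\delta_t=\delta_1^{\,t}$ (see \cite[Chapters 10 and 12]{La}).
For a primitive character $\psi$ of $G_m$, Kronecker's limit formula reads
\begin{equation}\label{kron}
L'(0,\psi)=-\frac1{24}\sum_{t\in G_m}\psi(t)\log|\delta_t|^2
\end{equation}
(see \cite{Me}; the denominators $\Delta(t\cO)$ only serve to normalize the covolumes, since $\psi$ is ramified).

We set $u_n:=N_{H_m/k_n}(\delta_1)$ and $\cE_n:=e\,(\Z_\ell\otimes\cO_{k_n}^\times)$, written additively.
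The $\ell$-power roots of unity of $k_n$ lie in $k$. Hence, by Dirichlet's theorem, $\cE_n$ is free of rank one over $R_n$.
Let $\tau$ generate $\Gal(k_n/k_{n-1})$. Then $u_n^{\tau-1}$ is a unit, and $\tau-1$ is invertible in $R_n$, so that $eu_n\in\cE_n$.

If $\ell=3$, then $eu_n\in3\cE_n$. Indeed $\delta_1$ has the form $\eta(p^mz)^{24}/\eta(z)^{24}$ with $z\in k$, and $\eta(p^mz)^8/\eta(z)^8$ is a modular function with rational Fourier coefficients.
Hence $u_n=v^3$ with $v\in k^{ab}$. Since $\mu_3\subset k$, the element $v^{\tau-1}$ is fixed by $\Gal(k^{ab}/k_n)$, for any lift of $\tau$.
So we may define an element of $\cE_n$ by
\[\varepsilon_n:=eu_n\quad\text{if }\ell\geq5,\qquad\varepsilon_n:=\tfrac13\,eu_n\quad\text{if }\ell=3.\]

\begin{prop}\label{index}
We have $[\cE_n:R_n\varepsilon_n]=\#(eA_{n,0})$.
\end{prop}

\begin{pf}
Let $Y$ be the group of divisors of degree zero supported on the infinite places of $k_n$. The regulator $\mathrm{Reg}_n$ is the determinant of the logarithmic map from units modulo torsion to $\mathbb R\otimes Y$.
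After inverting $p$, both lattices are split by $e$.
Up to powers of $p$, the determinant is $\mathrm{Reg}_{n-1}$ on the $(1-e)$-parts, and so it is $\mathrm{Reg}_n/\mathrm{Reg}_{n-1}$ on the $e$-parts.

The module $eY[1/p]$ is free of rank one over $e\Z[1/p][\Gamma_n]$. By \eqref{kron}, the determinant on the submodule generated by $u_n^{\tau-1}$ is, up to sign and a power of $p$,
\[24^{\varphi(p^n)}\prod_\psi L'(0,\psi),\]
where $\psi$ runs through the faithful characters of $\Gamma_n$.
By the class number formula, the product over $\psi$ equals $h(k_n)\mathrm{Reg}_n/h(k_{n-1})\mathrm{Reg}_{n-1}$, up to a rational factor prime to $\ell$.
Therefore $[\cE_n:R_n\,eu_n]$ is the $\ell$-part of $24^{\varphi(p^n)}h(k_n)/h(k_{n-1})$. We conclude by \eqref{split}.
\end{pf}

\section{Supersingular reduction.}\label{reduction}

In this section and the next one, $q\neq p$ is a prime which does not split in $k$. We assume that $q\geq5$, or that $q=3$ and $k=\Q(\sqrt{-3})$.
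Fix an embedding $\iota:\bar\Q\to\C_q$. By Lemma \ref{rational}, it maps $k_n$ into the completion of $k$. We write $\cO_q$ for the ring of integers of this completion.
Let $\lambda$ be a uniformizer of $\cO_q$: we take $\lambda=q$ if $q$ is inert, and the uniformizer chosen in Section \ref{ringclass} otherwise.
Let $V$ be the completion of the maximal unramified extension of $\cO_q$.

A homomorphism $\phi$ from $\cO_q^\times$ to $\Z_\ell$ or $\F_\ell$ gives a $\Gamma_n$-equivariant map
\[\hat\phi(u):=\sum_{\sigma\in\Gamma_n}\phi(\iota u^\sigma)\,\sigma^{-1}\]
on the $p$-units of $k_n$. It induces an $R_n$-linear map from $\cE_n$ to $R_n$ or $R_n/\ell$.
If $\phi$ extends to a group containing all the $\iota\delta_t$, then
\begin{equation}\label{hat}
\hat\phi(eu_n)=e\sum_{t\in G_m}\phi(\iota\delta_t)\,t^{-1}.
\end{equation}
Our purpose is to express the $\iota\delta_t$, for all $m$, by a single function on a compact space.

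Through $\iota$, the curve $\C/\cO$ has a model $E$ over $V$ with good reduction (see \cite{ST}). Let $\omega$ generate its invariant differentials, so that $\alpha^*\omega=\alpha\omega$ for $\alpha\in\cO$.
The special fibre $\bar E$ is supersingular. Its endomorphism ring $\cR\supset\cO$ is a maximal order in the quaternion algebra $B$ ramified at $q$ and $\infty$.
For a prime $v\neq q$ we identify the Tate module $T_v\bar E$ with $\Z_v\otimes\cO$, and $\cR_v$ with its ring of $\Z_v$-linear endomorphisms. Also $\cR_q=\mathrm{End}(\bar E[q^\infty])$.

Let $g\in\hat B^{(q)\times}\times\cR_q^\times$. The lattice $g\hat\cO^{(q)}$ defines an elliptic curve $\bar E_g$, with a quasi-isogeny $\pi:\bar E_g\to\bar E$ prime to $q$.
By the Serre--Tate theorem, the isomorphism $g_q^{-1}\pi:\bar E_g[q^\infty]\to\bar E[q^\infty]$ defines a lift $E_g$ over $V$, with an isomorphism $E_g[q^\infty]\simeq E[q^\infty]$.
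Let $\omega_g$ be the pull-back of $\omega$, and set
\[\Delta_q(g):=\Delta(E_g,\omega_g)/\Delta(E,\omega)\in V^\times.\]
The pair $(E_g,\omega_g)$ does not change when $g$ is multiplied on the left by an element of $B^\times\cap\cR_q^\times$.
So $\Delta_q$ extends to a function on the compact space
\[X:=B^\times\backslash\hat B^\times.\]
It is continuous, because an element of $\cR_q^\times$ close to $1$ lifts to $E[q^\infty]$ modulo a high power of $\lambda$.
It is right invariant under $\hat\cR^{(q)\times}$, and
\begin{equation}\label{weight}
\Delta_q(g\alpha)=\alpha^{12}\Delta_q(g)\qquad(\alpha\in\cO_q^\times).
\end{equation}

We use the basis $(1,\vartheta)$ to identify $B_p^\times$ with $\mathrm{GL}_2(\Q_p)$, and we put $x_m:=\mathrm{diag}(1,p^m)\in B_p^\times$.
If $g_q=1$, then $E_g$ is the curve isogenous to $E$ with lattice $k\cap g\hat\cO$. Hence
\begin{equation}\label{delta}
\iota\delta_t=\Delta_q(tx_m)/\Delta_q(t)
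\end{equation}
whenever $t_q=1$. By left invariance and \eqref{weight}, this holds for all $t\in\hat k^\times$.

We shall compute $\Delta_q$ from two standard facts of crystalline theory (see \cite{BBM} and \cite[\S2]{BO}; the ideal $\lambda V$ has divided powers).
First, $H^1_{dR}(E'/V)$ depends only on the special fibre of an elliptic curve $E'$ over $V$, and is functorial in the $q$-divisible group of that fibre. We call the class of a differential in this module its \emph{period vector}.
Second, consider an elliptic curve over $V[[u]]$ with a differential $\omega(u)$, and let $\nabla$ be the Gauss--Manin derivative with respect to $u$. Then for $u_0\in\lambda V$, the period vector of $\omega(u_0)$ is
\begin{equation}\label{taylor}
\sum_{i\geq0}\frac{u_0^i}{i!}\,(\nabla^i\omega)(0).
\end{equation}

\section{Equidistribution.}

For a compact open subgroup $H$ of $\hat B^\times$, the reduced norm maps $X/H$ to $Z_H:=\Q_{>0}\backslash\hat\Q^\times/\Nrd(H)$.
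The next statement is \cite[Corollary 2.10]{CV}, for the base field $\Q$ and the definite algebra $B$. Its proof relies on Ratner's theorem.

\begin{theo}[Cornut--Vatsal]\label{CV}
Let $d_1,\dots,d_s\in\hat k^\times$ have $p$-components which are pairwise distinct modulo $k^\times\Q_p^\times$. Let $\mathcal G$ be a compact open subgroup of $\hat k^\times$.
For all but finitely many points $x$ in the image of $B_p^\times$ in $k^\times\backslash\hat B^\times/H$, the following holds.
Every $(y_1,\dots,y_s)\in(X/H)^s$ such that $\Nrd(y_i)=\Nrd(d_ix)$ in $Z_H$ for all $i$ is equal to $(d_1tx,\dots,d_stx)$ for some $t\in\mathcal G$.
\end{theo}

We write $B_q^1$ for the group of elements of reduced norm $1$ in $B_q$. For a function $\Phi$ on $X$, we put $\Phi^\Pi(g):=\sum_{\pi\in\Pi}\Phi(g\pi)$.

\begin{prop}\label{unit}
Let $\Phi:X\to\F_\ell$ be locally constant and right invariant under $\cR_p^\times$. For all large $n$ the following holds.
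Let $f:G_m\to\F_\ell$ be such that $t\mapsto f(t)-\Phi(tx_m)$ is constant on each coset of $\cO_p^\times$ in $\hat k^\times$.
If $\Phi^\Pi$ is not constant on $x_mB_q^1$, then $e\sum_{t\in G_m}f(t)t^{-1}$ is a unit of $R_n/\ell$.
\end{prop}

\begin{pf}
Let $\F:=\F_\ell(\mu_{2p})$, and let $p^r$ be the number of $p$-power roots of unity in $\F$.
Then $\F(\mu_{p^n})/\F$ has degree $p^{n-r}$, and every element of $\mu_{p^n}$ outside $\F$ has trace zero.
Put $n_b:=\left(\begin{smallmatrix}1&0\\b&p^r\end{smallmatrix}\right)\in B_p^\times$. For a primitive $p^r$-th root of unity $\zeta\in\F$, set
\[\Psi_\zeta(g):=\sum_{b\bmod p^r}\zeta^b\,\Phi^\Pi(gn_b).\]
Choose $H=H_pH^{(p)}$, with $H_p\subseteq\cR_p^\times$, under which all the $\Psi_\zeta$ are right invariant.
Choose ideles $d_1=1,d_2,\dots,d_s$ representing $D/D_1$. By Lemma \ref{rational}, they satisfy the hypothesis of Theorem \ref{CV}.
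None of these choices depends on $n$.

Suppose that $\sum_t\psi(t)f(t)=0$ for some faithful character $\psi:\Gamma_n\to\bar\F_\ell^\times$.
For $n$ large, $b\mapsto1+bp^{m-r}\vartheta$ is a homomorphism $\Z/p^r\Z\to G_m$, which maps isomorphically onto the subgroup of order $p^r$ in $\Gamma_n$. Let $\zeta:=\psi(1+p^{m-r}\vartheta)$.
For $\tau\in\cO_p^\times$, we multiply our relation by $\psi(\tau)^{-1}$ and take the trace to $\F$. This gives
\[\sum_{d\in D}\ \sum_{b\bmod p^r}\zeta^b\,f\big(d\tau(1+bp^{m-r}\vartheta)\big)=0.\]
We may let $d$ run through the ideles $d_i\pi$ with $\pi\in\Pi$. As $\sum_b\zeta^b=0$, we may also replace $f(t)$ by $\Phi(tx_m)$.
The matrices $(1+bp^{m-r}\vartheta)x_m$ and $x_{m-r}n_b$ define the same lattice, and they commute with $\Pi$. Hence
\begin{equation}\label{relation}
\sum_{i=1}^s\Psi_\zeta(d_i\tau x_{m-r})=0\qquad\text{for all }\tau\in\cO_p^\times.
\end{equation}

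We apply Theorem \ref{CV} with $\mathcal G:=\cO_p^\times\times(H^{(p)}\cap\hat k^{(p)\times})$, whose second factor acts trivially on our points.
The lattice defined by $\tau x_{m-r}$ has conductor $p^{m-r}$. So for $n$ large, none of the points $\tau x_{m-r}$ is exceptional.
We let $y_1$ vary while $y_2,\dots,y_s$ stay fixed. By \eqref{relation}, $\Psi_\zeta$ is constant on $\tau x_{m-r}\mathrm{SL}_2(\Q_p)$.
Right translation by $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ multiplies $\Psi_\zeta$ by $\zeta^{-1}$, so this constant is zero.
Since $p$ is unramified, every element of $\Z_p^\times$ is the norm of some $\tau$.
Thus $\Psi_\zeta(g)=0$ for all $g\in B_p^\times$ with $\det g\in p^{m-r}\Z_p^\times$.

For $c\in\Z_p^\times$ we have $\mathrm{diag}(1,c)n_b=n_{cb}\,\mathrm{diag}(1,c)$. So the same vanishing holds for every primitive $\zeta$.
By Fourier inversion on $\Z/p^r\Z$, we get $\Phi^\Pi(gn_0)=\Phi^\Pi(gn_{p^{r-1}})$ for these $g$.
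Therefore the restriction of $\Phi^\Pi$ to $x_m\mathrm{SL}_2(\Q_p)$ is right invariant under $n_0^{-1}n_{p^{r-1}}=\left(\begin{smallmatrix}1&0\\1/p&1\end{smallmatrix}\right)$.
This matrix and $\mathrm{SL}_2(\Z_p)$ generate $\mathrm{SL}_2(\Q_p)$, so the restriction is constant.
By strong approximation, $B^1\mathrm{SL}_2(\Q_p)$ is dense in $\hat B^1$.
Hence $\Phi^\Pi$ is constant on $\hat B^1x_m$, which contains $x_mB_q^1$.
\end{pf}

\section{Semi-local units for $\ell\geq5$.}

\begin{prop}\label{generator}
If $\ell\geq5$, then $\cE_n=R_n\varepsilon_n$ for all large $n$.
\end{prop}

\begin{pf}
Take a prime $q>\max(p,3)$ which is congruent to $-1$ modulo $\ell\,\mathrm{disc}(k)$. It is inert in $k$.
Supersingular curves have canonical models over $\F_{q^2}$, on which all isogenies are defined (see \cite{Se}). So the reduction of $\Delta_q$ takes values in $\F_{q^2}^\times$.

Let $\chi:\F_{q^2}^\times\to\F_\ell$ be a surjective homomorphism, and put $\Phi:=\chi\circ\Delta_q$.
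As $\ell\nmid q-1$, there is $\alpha\in\cO_q^\times$ of norm $1$ with $\chi(\alpha)\neq0$. By \eqref{weight},
\[\Phi^\Pi(x_m\alpha)-\Phi^\Pi(x_m)=12\,\#(\Pi)\,\chi(\alpha)\neq0.\]
By \eqref{delta}, Proposition \ref{unit} applies to $f(t):=\chi(\iota\delta_t)$. By \eqref{hat}, $\hat\chi(\varepsilon_n)$ is then a unit of $R_n/\ell$. So $\varepsilon_n$ generates $\cE_n$.
\end{pf}

When $\ell$ does not split in $k$, we take $q=\ell$ and we define a surjective homomorphism
\[b:\cO_\ell^\times\longrightarrow\Z_\ell,\qquad b(u):=\frac1{2\ell}\,\Tr\log u.\]

\begin{prop}\label{bunit}
If $\ell\geq5$ does not split in $k$, then $\hat b(\varepsilon_n)\in R_n^\times$ for all large $n$.
\end{prop}

\begin{pf}
Let $e_0\in\{1,2\}$ be the ramification index of $\ell$ in $k$. We choose $\bj\in\cR_\ell$ with $\bj\alpha=\bar\alpha\bj$ for $\alpha\in\cO_\ell$, and with $\nu:=\bj^2\in\ell\Z_\ell^\times$.
If $e_0=2$, we take $\bj=\lambda\bj_0$, where $\bj_0^2$ is a non-square unit of $\Z_\ell$. Then $\nu=-\lambda^2\bj_0^2$.
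The elements $h_\pm:=\sqrt{1+\nu}\pm\bj$ lie in $B_\ell^1$ and are inverse to each other. We claim that for all $g\in X$,
\begin{equation}\label{second}
\frac{\Delta_\ell(gh_+)\,\Delta_\ell(gh_-)}{\Delta_\ell(g)^2}\equiv1-12e_0\nu\pmod{\ell\lambda}.
\end{equation}

We may assume $g_\ell\in\cR_\ell^\times$. The isomorphism of $\ell$-divisible groups identifies $H^1_{dR}(E_g/V)$ with $H^1_{dR}(E/V)$, and $\omega_g$ with $\omega$.
Consider the universal deformation of $\bar E_g$ over $V[[u]]$, with fibre $E_g$ at $u=0$. Choose a differential $\omega(u)$ extending $\omega_g$, and let $\Delta(u)\in V[[u]]^\times$ be its discriminant.
By the Kodaira--Spencer isomorphism, $\omega$ and $\eta:=(\nabla\omega)(0)$ form a basis.

The ring $\cR_\ell$ acts on the cotangent line of $\bar E$ through its residue field. We apply this to $\bj$ if $e_0=1$, and to $\bj_0$ if $e_0=2$. In both cases we obtain
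\[\bj^*\omega=\theta\omega+\ell c\,\eta,\qquad c\in V,\quad\theta\in\lambda V,\quad\nu-\theta^2\equiv e_0\nu\pmod{\ell\lambda}.\]
The pair attached to $gh_\pm^{-1}$ is the fibre at some $u_\pm\in\lambda V$, with a differential $t_\pm\omega(u_\pm)$. Its period vector is
\[h_\pm^*\omega=(\sqrt{1+\nu}\pm\theta)\,\omega\pm\ell c\,\eta.\]
Since $\ell\geq5$, we have $u_\pm^i/i!\in u_\pm\lambda V$ for $i\geq2$. Comparing with \eqref{taylor}, we find
\[u_\pm\equiv\pm\ell c\quad\text{and}\quad t_\pm\equiv\sqrt{1+\nu}\pm\theta\pmod{\ell\lambda}.\]
The left side of \eqref{second} is $(t_+t_-)^{-12}\Delta(u_+)\Delta(u_-)/\Delta(0)^2$. This is congruent to $(1+\nu-\theta^2)^{-12}$, which proves the claim.

Now let $\pr:V\to\cO_\ell$ be an $\cO_\ell$-linear retraction. We extend $b$ to $V^\times$ by $b(u):=\frac1{2\ell}\Tr\,\pr\log u$, and we let $\Phi$ be $b\circ\Delta_\ell$ modulo $\ell$.
Conjugation by an element of $\Pi$ fixes or exchanges $h_+$ and $h_-$. So \eqref{second} gives
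\[\Phi^\Pi(x_mh_+)+\Phi^\Pi(x_mh_-)-2\Phi^\Pi(x_m)=-12\,\#(\Pi)\,e_0\,\nu/\ell\neq0.\]
We conclude by Proposition \ref{unit}, \eqref{delta} and \eqref{hat}.
\end{pf}

\section{Semi-local units for $\ell=3$.}

In this section $k=\Q(\sqrt{-3})$, $q=\ell=3$, $\lambda=\sqrt{-3}$, and $\rho:=(-1+\lambda)/2$. We fix $i\in V$ with $i^2=-1$.
We have $\cO_3^\times=\mu_6\times\exp(3\cO_3)$, so we can write
\[\log u=3\big(b(u)+\lambda c(u)\big),\qquad b(u),c(u)\in\Z_3.\]
Here $b$ is the homomorphism of the previous section.

Consider the curves
\[E(u):\ Y^2=T^3+uT^2-T,\qquad\omega(u):=dT/Y\qquad(u\in\lambda V).\]
Their discriminant is a constant multiple of $u^2+4$, and their special fibre is $\bar E:Y^2=T^3-T$.
Every lift of $\bar E$ over $V$ is one of them: by Hensel's lemma one can move a root of the cubic to $0$, and then rescale.
The curve $E(\lambda)$ has the automorphism $T\mapsto\rho T+\rho^{-1}$, which multiplies $\omega(\lambda)$ by $\rho$. So we take $(E,\omega):=(E(\lambda),\omega(\lambda))$.

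The map $(T,Y)\mapsto(-T,iY)$ is an isomorphism $E(-u)\to E(u)$, which pulls $\omega(u)$ back to $i\,\omega(-u)$.
Its reduction $\bj$ satisfies $\bj^2=-1$ and $\bj\rho=\bar\rho\bj$. We have $\cR=\cO\oplus\cO\bj$, and this order has class number one.
Hence every $g\in X$ is represented by some $\kappa\in\hat\cR^\times$. We write
\[\kappa_3^{-1}=x+y\bj\quad(x,y\in\cO_3),\qquad N(g):=x\bar x+y\bar y\in\Z_3^\times.\]
Then $E_\kappa$ is a lift of $\bar E$, and the period vector of $\omega_\kappa$ is $x\omega+y\,\bj^*\omega$.

We denote by $\Z_3\langle z\rangle$ the ring of power series whose coefficients tend to $0$.

\begin{lm}\label{formula}
There is $F\in1+3\Z_3\langle w^2\rangle$ such that for all $g\in X$,
\[\Delta_3(g)=(x^3-iy^3)^{-4}\,F(w),\qquad\text{where}\quad w:=\frac{x^3+iy^3}{x^3-iy^3}.\]
\end{lm}

\begin{pf}
A direct computation gives the Picard--Fuchs equation
\[\Big((u^2+4)\partial_u^2+2u\,\partial_u+\frac14\Big)\frac{dT}Y=-\frac12\,d\Big(\frac{T^2(T^2+1)}{Y^3}\Big).\]
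By \eqref{taylor}, the period vector of $\omega(u)$ is $\phi_0(u)\,\omega(0)+\phi_1(u)\,(\nabla\omega)(0)$, where
\[\phi_0(u)=\sum_{r\geq0}(-1)^r\frac{(1/4)_r^2}{(2r)!}u^{2r},\qquad\phi_1(u)=\sum_{r\geq0}(-1)^r\frac{(3/4)_r^2}{(2r+1)!}u^{2r+1}.\]
For $r\geq1$ we have $\ord_3(2r)!\leq r-1$ and $\ord_3(2r+1)!\leq r$, and $3$ divides $(3/4)_r$. Moreover $(1/4)_r$ and $(3/4)_r$ tend to $0$ in $\Z_3$. Therefore
\[P(z):=\frac{\phi_0(\lambda z)}{\phi_0(\lambda)}\in1+3\Z_3\langle z^2\rangle,\qquad Q(z):=\frac{\ph_1(\lambda z)}{\phi_1(\lambda)}\in z\,(1+3\Z_3\langle z^2\rangle).\]
The period vector of $\omega(\lambda z)$ is $P(z)v_++Q(z)v_-$, where $v_++v_-=\omega$ and $i(v_+-v_-)=\bj^*\omega$.
The vectors $\omega$ and $\bj^*\omega$ are independent, since $\rho^*$ acts on them by $\rho$ and $\bar\rho$.

Take $z\in V$ and $t\in V^\times$. Write the period vector of $t\,\omega(\lambda z)$ as $x\omega+y\,\bj^*\omega$, now with $x,y\in V$.
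Then $x+iy=tP(z)$, and $s:=(x-iy)/(x+iy)$ equals $Q(z)/P(z)$.
By successive approximation, $z$ is given by a series in $s\,(1+3\Z_3\langle s^2\rangle)$. We have
\[x^3-iy^3=\tfrac14(x+iy)^3(1+3s^2),\qquad w=\frac{s(s^2+3)}{1+3s^2}.\]
The discriminant of our pair, divided by $\Delta(E,\omega)$, is
\[t^{-12}(4-3z^2)=(x+iy)^{-12}P(z)^{12}(4-3z^2)=(x^3-iy^3)^{-4}F,\]
with $F\in1+3\Z_3\langle s^2\rangle$.

It remains to write $F$ as a series in $w$.
Let us change the identification of the special fibre by $\rho$. This replaces $(x,y)$ by $(\rho x,\bar\rho y)$, and so $s$ by $s':=(s-\lambda)/(1-\lambda s)$. It affects neither the discriminant nor $x^3\pm iy^3$.
So $F$ and $w$ are invariant under the substitution $s\mapsto s'$, which has order $3$.
Since $w\equiv s^3\bmod3$, we can write $F=F_0+F_1s+F_2s^2$ with $F_0-1,F_1,F_2\in3\Z_3\langle w\rangle$.
The same equation holds with $s$ replaced by each of its three distinct transforms, in the domain $\cO_3\langle s\rangle$. Hence $F_1=F_2=0$.
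Finally $F$ is even in $w$, because it is even in $s$ and $w$ is odd in $s$.
\end{pf}

In particular $\Delta_3$ takes values in $\cO_3[i]$. Let $\pr:\cO_3[i]\to\cO_3$ be half the trace, and put $\Theta:=\pr\log\Delta_3$.
We call $g$ \emph{even} if $N(g)\equiv1\bmod3$; then exactly one of $x,y$ is divisible by $\lambda$.
Otherwise we call $g$ \emph{odd}; then $x$ and $y$ are units.

\begin{lm}\label{digits}
There are locally constant functions $\beta,\gamma:X\to\Z/9\Z$, right invariant under $\hat\cR^{(3)\times}$ and under $\Pi$, and a function $\Theta_0$ on $\Z_3^\times$, such that
\[\Theta(g)\equiv\Theta_0(N(g))+9\big(\beta(g)+\lambda\gamma(g)\big)\pmod{81},\]
and such that:

$\mathrm{(i)}$ if $g$ is even, then $\beta\bmod3$ is not constant on $gB_3^1$;

$\mathrm{(ii)}$ if $g$ is odd, then $\beta(g)\equiv0\bmod3$, and neither $\beta/3\bmod3$ nor $\gamma\bmod3$ is constant on $gB_3^1$.
\end{lm}

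\begin{pf}
The sixth power of a unit of $\cO_3$ is congruent to $1$ modulo $9$, and
\[w^2-1=\frac{4ix^3y^3}{(x^3-iy^3)^2},\qquad w^2+1=\frac{2(x^6-y^6)}{(x^3-iy^3)^2}.\]
Hence $w^2=\pm(1+\xi)$ with $\lambda^3\mid\xi$, the sign being $+$ for even $g$ and $-$ for odd $g$.
Changing $i$ into $-i$ changes $w^2$ into $w^{-2}\equiv\pm(1-\xi)\bmod27$.
Since $\log F\in3\Z_3\langle w^2\rangle$, the terms linear in $\xi$ cancel in $\pr\log F(w)$. By Lemma \ref{formula}, there are two constants $C_\pm$ such that
\begin{equation}\label{theta}
\Theta(g)\equiv C_\pm-2\log(x^6+y^6)\pmod{81}.
\end{equation}
The non-trivial element of $\Pi$ acts by $(x,y)\mapsto(x,-y)$, which preserves \eqref{theta}.
On $gB_3^1$, the pair $(x,y)$ takes all values with $x\bar x+y\bar y=N$, where $N:=N(g)$.
Recall that the norms of the units of $\cO_3$ form the group $1+3\Z_3$.

For even $g$ we put $\Theta_0:=C_+$. If $\lambda\mid y$, then $\Theta-\Theta_0\equiv-12\log x\bmod27$. Taking traces, we get $\beta\equiv(x\bar x-1)/3\bmod3$.
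The choices $y=0$ and $y=\lambda$ give $x\bar x=N$ and $x\bar x=N-3$. This proves (i).

For odd $g$, we have $x^6\equiv1+6\log x\bmod81$, and likewise for $y$. So
\[\Theta(g)\equiv C_--2\log2-3\log(x\bar x\,y\bar y)-3\log\frac{xy}{\bar x\bar y}\pmod{81}.\]
Put $d:=(x\bar x-y\bar y)/3\in\Z_3$. Then $4x\bar x\,y\bar y=N^2-9d^2$.
With $\Theta_0(N):=C_--2\log2-3\log(N^2/4)$, we obtain
\[\beta\equiv3d^2\pmod9,\qquad9\lambda\gamma\equiv-3\log\frac{xy}{\bar x\bar y}\pmod{81}.\]
For fixed $N$, the number $d$ takes every value in $\Z_3$. Multiplying $x$ by $\exp(3\lambda)$, which has norm $1$, changes $\gamma$ by $-2$. This proves (ii).
\end{pf}

\begin{prop}\label{three}
For all large $n$:

$\mathrm{(i)}$ if $p^m\equiv1\bmod3$, then $\hat b(\varepsilon_n)\in R_n^\times$;

$\mathrm{(ii)}$ if $p^m\equiv2\bmod3$, then $\hat b(\varepsilon_n)\in3R_n^\times$ and $\hat c(\varepsilon_n)\in R_n^\times$.

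\noindent In both cases $\cE_n=R_n\varepsilon_n$.
\end{prop}

\begin{pf}
Every element of $G_m$ is represented by some $t\in\cO_p^\times$. For such a $t$ we have $\Theta(t)=0$ and $N(tx_m)=p^m$.
By \eqref{delta} and Lemma \ref{digits}, there are functions $f_1,f_2:G_m\to\Z/9\Z$ such that
\[\pr\log\iota\delta_t\equiv\Theta_0(p^m)+9\big(f_1(t)+\lambda f_2(t)\big)\pmod{81},\]
and $3$ divides $f_1$ in case (ii).
Now $eu_n=3\varepsilon_n$, and $e$ kills $\sum_{t\in G_m}t$. So \eqref{hat} gives
\[\hat b(\varepsilon_n)\equiv e\sum_tf_1(t)t^{-1},\qquad\hat c(\varepsilon_n)\equiv e\sum_tf_2(t)t^{-1}\pmod9.\]
For an arbitrary idele $t$, both $\Theta(t)$ and $N(tx_m)$ depend only on $t\cO_p^\times$, and $N(tx_m)\equiv p^m\bmod 3$.
By \eqref{delta}, the differences $f_1(t)-\beta(tx_m)$ and $f_2(t)-\gamma(tx_m)$ also depend only on $t\cO_p^\times$.

We apply Proposition \ref{unit} to the following pairs $(\Phi,f)$, reduced modulo $3$. In case (i) we take $(\beta,f_1)$. In case (ii) we take $(\gamma,f_2)$ and $(\beta/3,f_1/3)$, where $\beta/3$ is extended by zero to the even points.
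Each time $\Phi^\Pi=2\Phi$, which is not constant on $x_mB_3^1$ by Lemma \ref{digits}.
The last assertion holds because a linear form on $\cE_n$ sends $\varepsilon_n$ to a unit.
\end{pf}

\section{Proof of Theorem \ref{main}.}

Let $n$ be large. None of the conditions imposed on $n$ will depend on $a$.
By Propositions \ref{generator} and \ref{three} we have $\cE_n=R_n\varepsilon_n$. So Proposition \ref{index} gives
\begin{equation}\label{bottom}
eA_{n,0}=0.
\end{equation}

Now let $1\leq a<\infty$. We put $K:=K_{n,a}$ and $G:=\Gal(K/k_n)\simeq\Z/\ell^a\Z$.
The extension $K/k_n$ is totally ramified above $\ell$ and unramified elsewhere.
Let $M$ be the largest unramified $\ell$-extension of $K$ which is abelian over $k_n$.
Since $G$ is cyclic, $\Gal(M/K)$ is the module of coinvariants $(A_{n,a})_G$. Class field theory gives an exact sequence of $\Gamma_n$-modules
\[\Z_\ell\otimes\cO_{k_n}^\times\longrightarrow\bigoplus_{v\mid\ell}G\longrightarrow\Gal(M/k_n)\longrightarrow A_{n,0}\longrightarrow0,\]
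in which the first map is given by the norm residue symbols.
The group $\Gamma_n$ acts trivially on $G$, so $eG=0$. With \eqref{bottom}, we deduce
\begin{equation}\label{genus}
(eA_{n,a})_G\simeq\mathrm{Cok}\Big(\cE_n\longrightarrow e\bigoplus_{v\mid\ell}G\Big).
\end{equation}

Assume that $\ell$ splits in $k$. By Lemma \ref{rational}, $\Gal(k_n/k_{n-1})$ fixes every $v\mid\ell$ when $n$ is large. So the right side of \eqref{genus} is zero, and $eA_{n,a}=0$ by Nakayama's lemma.

Assume that $\ell$ does not split. Then $\Gamma_n$ permutes the places $v\mid\ell$ simply transitively.
The symbol of a local unit $u$ in the cyclotomic extension is computed from its norm to $\Q_\ell$. For a suitable isomorphism $G\simeq\Z/\ell^a\Z$, it is $b(u)$ modulo $\ell^a$. So \eqref{genus} becomes
\[(eA_{n,a})_G\simeq R_n/\big(\ell^a,\hat b(\varepsilon_n)\big).\]
This is zero if $\ell\geq5$, by Proposition \ref{bunit}. It is also zero if $\ell=3$ and $p^m\equiv1\bmod3$, by Proposition \ref{three}. In these cases $eA_{n,a}=0$ again.

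We are left with $\ell=3$ and $p^m\equiv2\bmod3$. By Proposition \ref{three},
\[(eA_{n,a})_G\simeq R_n/3R_n,\]
and we have to show that $G$ acts trivially on $eA_{n,a}$.
We view $W:=\cE_n/3\cE_n$ as a subgroup of $k_n^\times/k_n^{\times3}$.
The kernel of $k_n^\times/k_n^{\times3}\to K^\times/K^{\times3}$ is generated by $\rho$, which is killed by $e$.
Hence $M':=K(\sqrt[3]W)$ has degree $\#(R_n/3R_n)$ over $K$.

The map $\hat b$ vanishes modulo $3$ on $W$. So at each place above $3$, an element $u$ of $W$ is the product of a cube, a power of $\rho$, and $\exp(3\lambda c(u))$.
Now $\rho$ is a cube in $K$, and a cube root of $\exp(3\lambda)$ generates the unramified cubic extension of $\Q_3(\rho)$.
So $M'/K$ is unramified, and a prime above $3$ splits in $K(\sqrt[3]u)$ if and only if $c(u)\equiv0\bmod3$ at that place.
Since $\hat c$ is injective on $W$, the Frobenius elements of the primes above $3$ generate $\Gal(M'/K)$.

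The field $M'$ is abelian over $k_n$, and $e$ acts as the identity on $\Gal(M'/K)$. So the Artin map $(eA_{n,a})_G\to\Gal(M'/K)$ is surjective. It is an isomorphism, because both groups have the same order.
Thus the $e$-components of the classes of the primes above $3$ generate $(eA_{n,a})_G$. By Nakayama's lemma, they generate $eA_{n,a}$ over $\Z_3[G]$.
These classes are fixed by $G$, and therefore $eA_{n,a}\simeq R_n/3R_n$.

Finally, the norm maps $eA_{n,a+1}\to eA_{n,a}$ are surjective. For $a\geq1$ they relate groups of the same order, so they are isomorphisms. This gives the case $a=\infty$, and completes the proof of Theorem \ref{main}.
\hfill$\square$
\medskip

\noindent\textsl{Proof of Corollary \ref{counter}.}
The $n$-th layer is $K_{n,1}$. By \eqref{split} and Theorem \ref{main} (ii), for $n$ large, $\ord_3(h_n)-\ord_3(h_{n-1})$ equals $\varphi(p^n)$ if $m$ is odd, and $0$ if $m$ is even.
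The integer $m$ is odd exactly when $n=n'$, and $\varphi(p^n)=(p^{n+1}-p^{n-1})/(p+1)$. The formula follows.
The sequence $\ord_3(h_n)/p^n$ then has the two limit points $p/(p+1)$ and $1/(p+1)$, which rules out \eqref{wash}.
\hfill$\square$

\begin{rmq}
When $\ell\geq5$ splits in $k$, the argument uses only \eqref{bottom} and the finite decomposition of $\ell$. So Theorem \ref{main} $\mathrm{(i)}$ then holds, with the same $n_0$, for the compositum of $k_n$ with any $\Z_\ell$-extension of $k$. This includes the split prime extension considered in \cite{Vi}.
\end{rmq}

\end{document}
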